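\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\widetilde O}
\newcommand{\tol}{\mathrm{tol}}
\DeclareMathOperator{\curl}{\mathbf{curl}}
\DeclareMathOperator{\diag}{diag}
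\DeclareMathOperator{\Imag}{Im}

\begin{document}

\title[Domain decomposition for Maxwell in disordered media]
{Domain decomposition and sub-ballistic transport for the high-frequency
time-harmonic Maxwell equations in disordered media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study edge-element discretisations of the time-harmonic Maxwell equations,
with a fixed number of degrees of freedom per wavelength, in media with no
regularity. For a conductivity of order one, the best known bound on the cost
of solving the linear system is $O(k^4)$, and preconditioning with absorption
returns this bound whatever absorption is chosen. We prove that, after a random
perturbation of the permittivity of any fixed amplitude, however small, a
two-level Schwarz method solves the system in $O(k^{4-c})$ operations with high
probability. The unperturbed medium is arbitrary.

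The main ingredient is a theorem on transport: independent on-site disorder
makes waves spread polynomially more slowly than they do in a homogeneous
medium, in every dimension and for all times. In particular, the Anderson model
on $\mathbb{Z}^d$ has mean-square displacement $O(t^{2-\gamma})$ at every
positive disorder, for bounded potentials whose density vanishes to a
sufficiently high finite order at the ends of its support. The exponents $c$
and $\gamma$ are positive but small.
\end{abstract}

\maketitle

\section{Introduction}

How many operations does it take to solve the time-harmonic Maxwell equations
at wavenumber $k$ in a rough medium? Bonazzoli, Dolean, Graham, Spence and
Tournier \cite{BDGST} analysed Schwarz preconditioners built from the problem
with added absorption. Their theory is for homogeneous media, and one of their
applications is a heterogeneous, conducting medium from medical imaging. In
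this paper we ask what preconditioning with absorption can achieve when the
medium varies arbitrarily on the scale of the wavelength. We show that disorder
can be used to reduce the cost. The technical core is \S\ref{sec:theory}, which
is a statement about random matrices and can be read independently of the
Maxwell equations.

\subsection{The Maxwell boundary value problems}

In a bounded Lipschitz polyhedron $\Omega\subset\R^3$ we consider
\begin{equation}\label{eq:pde}
\curl(\mu^{-1}\curl\bE)-(k^2\varepsilon+\ri k\sigma)\bE=\mathbf F .
\end{equation}
Each face of $\partial\Omega$ carries either the perfect electric conductor
condition or the impedance condition. The coefficients are real, symmetric and
bounded, with $\varepsilon$ and $\mu$ uniformly positive and $\sigma\ge0$.
They may depend on $k$, and we assume nothing about their regularity.

We discretise with $kh\sim1$, so that there are $N\sim k^3$ unknowns. Let $A$
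be the system matrix, scaled so that $\|A\|\lesssim1$, and let
\[
\rho:=\|A^{-1}\| .
\]
If $\sigma\ge\sigma_0>0$ then $\rho\lesssim k$. This is the case of absorption
$\xi\sim k$ in the notation of \cite{BDGST}.

\subsection{The cost of preconditioning with absorption}\label{sec:cost}

Adding absorption $\xi\sim k^2\eta$ replaces $A$ by $A_\eta:=A-\ri\eta I$. As in
\cite[\S1.2]{BDGST}, there are two requirements:
\begin{quote}
(i) $A_\eta^{-1}$ should be a good preconditioner for $A$;

(ii) $A_\eta$ should have a good preconditioner $B_\eta^{-1}$ that is cheap to
apply.
\end{quote}
For (i), $O(1+\eta\rho)$ outer iterations suffice.

For (ii), note that waves are damped over about $1/\eta$ wavelengths. A
polynomial approximation of $A_\eta^{-1}$ therefore has degree about $1/\eta$.
Alternatively one can use subdomains $1/\eta$ wavelengths wide, but their
sparse factors have $\eta^{-4}$ entries for $\eta^{-3}$ unknowns. Either way an
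inner solve costs about $k^3/\eta$ operations.

The total is $k^3\rho$ for every $\eta\ge1/\rho$, and this is $k^4$ when
$\rho\sim k$. Conjugate gradients on the normal equations gives the same bound.
Nested dissection \cite{Ge73,LRT79} costs $k^6$, and its exponent would still
be $4$ if matrices could be multiplied in quadratic time.

\subsection{Previous results on (i) and (ii)}

Requirement (i) was studied in \cite{GGS15} for the Helmholtz equation and in
\cite{Sp24} for the Maxwell equations. Requirement (ii) was proved for
$\xi\sim k^2$ in \cite{GSV17,BDGST}. For the Helmholtz equation it was proved
for smaller $\xi$ in \cite{GSZ20}, using subdomains that grow as $\xi$
decreases.

More recent two-level theories give iteration counts independent of $k$
\cite{GS25,GST26}. They leave an indefinite coarse problem that must itself
resolve the waves. One-level methods for the Maxwell equations in heterogeneous
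media are analysed in \cite{CGSY26}. None of these results gives a total cost
below $k^4$ for rough media.

\subsection{The main contributions of this paper}\

\noindent\textbf{Complexity.}
Take any medium as above and perturb its permittivity at random, with amplitude
$\lambda>0$ (see \S\ref{sec:random}). Theorem \ref{thm:main} shows that there
is a $c>0$ such that, with probability $1-O(k^{-c})$, the system is solved to
relative residual $\tol$ in
\[
O\big(k^{3-c}(k+\rho)\log(2/\tol)\big)
\]
operations, including all set-up. When $\sigma\ge\sigma_0>0$ this is
$O(k^{4-c}\log(2/\tol))$. The method uses subdomains that are polynomially
smaller than the damping length. It converges for every medium, and only its
running time depends on the disorder. The result is thus a smoothed analysis in
the sense of \cite{ST04}.

\smallskip\noindent\textbf{Transport.}
Theorem \ref{thm:transport} shows that independent diagonal disorder, added to
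any local real symmetric matrix, makes transport sub-ballistic by a power. No
periodicity, stationarity or largeness of the disorder is assumed. For the
Anderson model on $\mathbb Z^d$ this gives (Corollary \ref{cor:anderson})
\[
\Ex\sum_x|x|^2\,\big|\re^{-\ri tH}(x,0)\big|^2\le Ct^{2-\gamma}
\qquad\text{for all }t\ge1 .
\]

\smallskip\noindent\textbf{What is not proved.}
The exponents $c$ and $\gamma$ depend on $\lambda$ and on $kh$, and the values
given by the proof are very small. We do not claim that the method is faster in
practice, and we report no computations. In three dimensions one expects
$\gamma=1$ (diffusion), which we do not reach. Assumption \ref{ass:disorder}
excludes the uniform distribution. The random perturbation includes a shift of
the mean permittivity, because the transport bound is an average over the
spectral parameter. We prove no improvement on $k^4$ for unperturbed worst-case
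media.

\subsection{Discussion of the results in the context of the literature}\

\noindent\textbf{Fast solvers.}
Sweeping preconditioners \cite{EY11} are observed to have nearly linear cost in
smooth media. They rely on waves being rarely reflected, which is the opposite
of the mechanism used here. Low-rank compression of the factors is standard in
direct solvers \cite{Am15}, but in homogeneous media the ranks grow with $k$
\cite{EZ18}. We prove that disorder lowers the relevant ranks by a power.

\smallskip\noindent\textbf{Worst-case media.}
Augenstein \cite{Au26} showed that lossless dielectrics of bounded contrast can
encode general sparse linear systems. A solver for those cavities with cost
$N^\theta$, $\theta<4/3$, would improve on the best known sparse solver
\cite{Ke26}. Here $N^{4/3}\sim k^4$. There is no conflict with our theorem,
since those cavities are finely tuned and our bound grows with $\rho$.

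\smallskip\noindent\textbf{Transport in random media.}
The ballistic bound $O(t^2)$ holds for every potential. Localisation is known
at large disorder and near band edges \cite{FS83,AM93}, and near band edges
also for the Maxwell equations \cite{FK97}. Pure point spectrum rules out
ballistic motion \cite{Si90}. At weak disorder, diffusion is known up to times
that are a power of the inverse disorder \cite{ESY08,BDH25}. Diffusion for all
times is one of Simon's problems \cite{Si00}. To our knowledge, no bound better
than ballistic was known for all times at weak disorder in dimension $d\ge3$.

\smallskip\noindent\textbf{Origin of the techniques.}
The following ingredients are borrowed:
\begin{itemize}
\item rank-one perturbation theory and spectral averaging \cite{SW86};
\item the current--current correlation measure of linear response theory
\cite{KLM07}, of which $\cM$ and $\cV$ in \S\ref{sec:path} are two integrals;
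\item the idea of producing resonances by shifting the potential in a whole
box, from lower bounds on the density of states \cite{We81,HM08};
\item the Combes--Thomas estimate \cite{CT73}.
\end{itemize}
The absorbing walls of \S\ref{sec:dd} are an algebraic form of the impedance
transmission conditions of \cite{De91}.

\section{The Galerkin matrix, the random medium, and other preliminary results}

\subsection{Local matrices}

Let $\cI$ be a set of $N$ indices, which we call \emph{sites}. Each site $x$
has a position $\bp_x\in\R^d$, and each unit cube contains at most $n_0$ sites.
Distances in $\R^d$ are taken in the maximum norm. A matrix is \emph{local} if
its entries have modulus at most $n_0$ and its $(x,y)$ entry vanishes when
$|\bp_x-\bp_y|>1$.

\begin{assumption}[The disorder]\label{ass:disorder}
The variables $\omega_x$, $x\in\cI$, are independent and take values in
$[0,1]$. With $m(\omega):=\min\{\omega,1-\omega\}$, their densities satisfy
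\[
n_0^{-1}m(\omega)^a\le q_x(\omega)\le n_0\,m(\omega)^a ,
\]
where $a\ge9$ and $a>d+1$.
\end{assumption}

For $d\le7$ an example is the density proportional to $\omega^9(1-\omega)^9$.
Throughout the paper
\begin{equation}\label{eq:H}
H=H_0+\diag(\omega_x),\qquad H_0\text{ local, real and symmetric.}
\end{equation}

We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for
the Frobenius norm, and $\delta_x$ for the unit vectors. Constants hidden in
$\lesssim$ and $\sim$ may depend on $d$, $n_0$ and $a$. For the Maxwell
equations they may also depend on $\Omega$, $\lambda$, the bounds on the
coefficients and on $kh$, the type of element and the mesh regularity. They
never depend on $k$, $N$, or the spectral parameter. The notation $\tO$ also
hides powers of $\log k$.

\subsection{Discretisation and the random perturbation}\label{sec:random}

We use edge elements of any fixed order on a quasi-uniform mesh with $kh\sim1$.
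The basis functions are real and normalised in $L^2$. With $\Gamma_I$ the
impedance boundary, the sesquilinear form is
\[
\int_\Omega\Big(\mu^{-1}\curl\bE\cdot\overline{\curl\bv}
-(k^2\varepsilon+\ri k\sigma)\bE\cdot\overline\bv\Big)
-\ri k\int_{\Gamma_I}\bE_T\cdot\overline{\bv_T}.
\]
Mass lumping is allowed. The sites are the basis functions. The position
$\bp_x$ is the centre of the associated edge, face or element, divided by $h$.
All positions lie in a cube of side $O(k)$.

By the usual inverse inequalities, $k^{-2}$ times the Galerkin matrix has the
form $K-\ri S_0$, where $K$ and $S_0$ are local, real and symmetric and
$S_0\ge0$. The entries of $S_0$ are $O(1/k)$, apart from $O(k^2)$ boundary
entries that are $O(1)$.

Fix $\lambda>0$. Let the $\omega_x$ satisfy Assumption \ref{ass:disorder}, and
let $t$ be uniform on $[0,1]$ and independent of them. The perturbed matrix is
\begin{equation}\label{eq:pert}
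K-\ri S_0-\lambda\diag(t+\omega_x).
\end{equation}
For lumped lowest-order elements on a cubic mesh (the Yee scheme), this is
exactly the matrix obtained by adding $\lambda(t+\omega_x)$ to the permittivity
on edge $x$. For other elements it is a lumped version of such a perturbation.

Assumption \ref{ass:disorder} is invariant under $\omega_x\mapsto1-\omega_x$.
After this substitution and division by $\lambda$, \eqref{eq:pert} becomes
\begin{equation}\label{eq:A}
A=H-E-\ri S,\qquad E=1+t,\qquad S\ge0,\qquad\|S\|_F^2\lesssim k^2 ,
\end{equation}
with $H$ as in \eqref{eq:H} and $S$ local. If $\sigma\ge\sigma_0>0$ then
$S\gtrsim1/k$, and so $\rho\lesssim k$.

\subsection{Properties of the resolvent}

For $z=E+\ri\eta$ with $E\in\R$ and $\eta>0$, let
\[
R:=(H-z)^{-1},\qquad\psi_x:=R\delta_x,\qquad
\nu_x:=\Imag R_{xx}=\eta\|\psi_x\|^2 .
\]
Since $H$ is real and symmetric, $R^T=R$ and $R^*=\overline R$. The number
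$\nu_x$ is the local density of states, up to a factor $\pi$.

\begin{lemma}[Dependence on one site]\label{lem:one}
Fix $x$, fix $\omega_y$ for $y\ne x$, and let $\omega=\omega_x$ range over
$\R$. There are a matrix $R^0$, a vector $\hat\psi$ and a number
$\Sigma=u+\ri v$, all independent of $\omega$, such that
\begin{equation}\label{eq:rankone}
R=R^0+g\,\hat\psi\hat\psi^T,\qquad\psi_x=g\hat\psi,\qquad
g=R_{xx}=\frac1{\omega-\Sigma},\qquad v=\eta\|\hat\psi\|^2>0 .
\end{equation}
With $\theta:=\arg g\in(0,\pi)$ and $\zeta:=\re^{2\ri\theta}$,
\begin{equation}\label{eq:phase}
2\ri vg=\zeta-1,\qquad\nu_x=\frac v{|\omega-\Sigma|^2},\qquad
|\mathrm d\theta|=\nu_x\rd\omega .
\end{equation}
\end{lemma}

\begin{proof}
Let $R^0$ be the inverse of $H-z$ with row and column $x$ deleted, extended by
zero, and let $\hat\psi=\delta_x-R^0H\delta_x$. The first three identities in
\eqref{eq:rankone} are the Schur complement formula. The fourth follows from
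$v|g|^2=\Imag g=\eta\|\psi_x\|^2$. The identities \eqref{eq:phase} follow from
$g=1/(\omega-\Sigma)$.
\end{proof}

We call $\Sigma$ \emph{resonant} if $0<u<1$ and $v\le m(u)/2$. In that case the
interval $J_\Sigma:=[u-v,u+v]$ corresponds to $\theta\in[\pi/4,3\pi/4]$, and
\begin{equation}\label{eq:res}
q_x\sim m(u)^a,\qquad\nu_x\sim|g|\sim1/v\gtrsim1\qquad\text{on }J_\Sigma .
\end{equation}

\section{Domain decomposition}\label{sec:dd}

In this section $d=3$, $A$ is given by \eqref{eq:A}, $k$ is large, and
\[
\eta=k^{-1/7},\qquad A_\eta=A-\ri\eta I,\qquad1\le\ell\le1/\eta .
\]

\subsection{Definition of the subdomains and walls}

Tile $\R^3$ by cubes $Q$ of side $\ell$, with centres $\bc_Q$. Choose radii
$r_Q$ independently and uniformly in $[\ell,2\ell]$. The \emph{walls} are
\[
\Gamma:=\big\{x\in\cI:\ \big|\,|\bp_x-\bc_Q|-r_Q\big|\le1\text{ for some }Q\big\}.
\]
Let $P$ be the diagonal projection onto $\Gamma$. The following properties are
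immediate from the definition.
\begin{enumerate}
\item[(W1)] A cube of side $l\ge\ell$ contains $O(l^3/\ell)$ sites of $\Gamma$.
\item[(W2)] Each site belongs to $\Gamma$ with probability $O(1/\ell)$. These
events are independent for two sites at distance greater than $6\ell$.
\end{enumerate}

We add strong absorption on the walls and set
\[
A_\Gamma:=A_\eta-\ri P,\qquad Y:=A_\Gamma^{-1},\qquad T:=PA_\eta^{-1}P .
\]
Every principal submatrix of $A_\eta$ or of $A_\Gamma$ has imaginary part at
most $-\eta$. It therefore has an inverse of norm at most $1/\eta$. Using the
resolvent identity twice gives
\begin{equation}\label{eq:woodbury}
A_\eta^{-1}=Y-\ri YPY-YTY .
\end{equation}

\subsection{Definition of the local solves}

For a matrix $M$ and lengths $l<l^+$, define the one-level Schwarz operator
\[
\mathcal S(M;l,l^+):=\sum_Q\mathsf E_Q(\mathsf E_Q^TM\mathsf E_Q)^{-1}
\mathsf E_Q^T\one_Q .
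\]
Here $Q$ runs over a tiling by cubes of side $l$, and $\one_Q$ is the diagonal
projection onto the sites in $Q$. The matrix $\mathsf E_Q$ extends by zero from
the concentric cube $Q^+$ of side $l^+$. With a large constant $C_*$, let
\[
Y_1:=\mathcal S(A_\Gamma;\ell,C_*\ell\log k),\qquad
\ell':=C_*\eta^{-1}\log k,\qquad
\widehat R:=\mathcal S(A_\eta;\ell',3\ell').
\]
The operator $\widehat R$ is used only during the set-up.

\begin{lemma}[Accuracy of the local solves]\label{lem:local}
If $C_*$ is large enough, then $\|Y_1-Y\|\le k^{-5}$ and
$\|\widehat R-A_\eta^{-1}\|\le k^{-5}$.
\end{lemma}

\begin{proof}
Fix $Q$, let $M_Q:=\mathsf E_Q^TM\mathsf E_Q$, and let $c_0>0$ be small. We
define a diagonal weight $\Phi$ that vanishes on $Q$. Write
$\re^\Phi M_Q\re^{-\Phi}=M_Q+F$, so that
$F_{xy}=M_{xy}(\re^{\Phi_x-\Phi_y}-1)$.

For $M=A_\eta$ take $\Phi_x=c_0\eta\operatorname{dist}(\bp_x,Q)$. Then
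$\|F\|\le\eta/2$.

For $M=A_\Gamma$ take
\[
\Phi_x=c_0\ell^{-1}\min\{|\bc_{Q'}-\bc_Q|:\ |\bp_x-\bc_{Q'}|\le r_{Q'}\}.
\]
This differs from $c_0|\bp_x-\bc_Q|/\ell$ by at most $2c_0$. If
$|\bp_x-\bp_y|\le1$ and $\Phi_x\ne\Phi_y$, then some surface
$|\bp-\bc_{Q'}|=r_{Q'}$ separates the two sites, and so both lie in $\Gamma$.
Hence $F=PFP$ and $\|F\|\le1$.

In both cases the imaginary part of $M_Q+F$ is at most $-\eta/2$, and therefore
$\|\re^\Phi M_Q^{-1}\re^{-\Phi}\|\le2/\eta$. The contribution of $Q$ to
$M\mathcal S-I$ involves the local solution only within distance $1$ of
$\partial Q^+$. There $\Phi\gtrsim c_0C_*\log k$. Summing over at most $N$
cubes and multiplying by $\|M^{-1}\|\le1/\eta$ gives the result.
\end{proof}

\subsection{The coarse correction and the two-level preconditioner}

Write $P\widehat RP=T_{\rm near}+T_{\rm far}$, where $T_{\rm near}$ contains
the entries with $|\bp_x-\bp_y|\le6\ell$. Divide $T_{\rm far}$ into blocks
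according to the cubes of side $\ell'$. Each block row and each block column
has at most $27$ nonzero blocks.

In each block, discard the singular values below $1/200$, and call the result
$T_{\rm coarse}$. Set $\widetilde T:=T_{\rm near}+T_{\rm coarse}$. Then
\begin{equation}\label{eq:Tapprox}
\|T-\widetilde T\|\le\tfrac{27}{200}+k^{-5}\le\tfrac17 .
\end{equation}
The number $n_{\rm cs}$ of retained singular values satisfies
\begin{equation}\label{eq:ncs}
n_{\rm cs}\le200^2\,\|T_{\rm far}\|_F^2 .
\end{equation}
Guided by \eqref{eq:woodbury}, we define the preconditioner
\begin{equation}\label{eq:B}
B_\eta^{-1}:=Y_1-\ri Y_1PY_1-Y_1\widetilde TY_1 .
\end{equation}
By \eqref{eq:ncs}, the coarse correction is small if little of the Green's
function travels farther than $\ell$. The next section proves that this is so
for some $\ell\ll1/\eta$.

\section{Theory of transport in disordered media}\label{sec:theory}

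In this section $d$ is arbitrary and $H$ is given by \eqref{eq:H}. Let
$X=\diag(X_x)$, where $X_x$ is one coordinate of $\bp_x$.

\subsection{The mean-square displacement and the path towards the bound}
\label{sec:path}

Define
\[
W_x:=\|(X-X_x)\psi_x\|^2,\qquad
\cM(\eta):=\frac\eta\pi\int_\R\Ex\sum_xW_x\rd E
=\frac\eta\pi\int_\R\Ex\|[X,R]\|_F^2\rd E .
\]
Then $\cM(\eta)/N$ is the mean-square displacement at times of order $1/\eta$.

Take a real orthonormal eigenbasis of $H$, with eigenvalues $E_\alpha$, and let
$X_{\alpha\beta}$ be the entries of $X$ in this basis. Set
\[
r_\alpha:=\frac1{E_\alpha-z},\qquad\Delta_{\alpha\beta}:=E_\alpha-E_\beta,\qquad
\kappa_{\alpha\beta}:=\frac{\Delta_{\alpha\beta}^2}{\Delta_{\alpha\beta}^2+4\eta^2},
\qquad\cV(\eta):=\Ex\sum_{\alpha,\beta}X_{\alpha\beta}^2\kappa_{\alpha\beta}^2 .
\]

\begin{lemma}[A differential identity]\label{lem:ode}
We have
\begin{equation}\label{eq:ode}
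\cM=2\,\Ex\sum_{\alpha,\beta}X_{\alpha\beta}^2\kappa_{\alpha\beta},\qquad
-\eta\cM'=2\cM-4\cV,\qquad\cM(1)\lesssim N .
\end{equation}
\end{lemma}

\begin{proof}
The entries of $[X,R]$ are $X_{\alpha\beta}\Delta_{\alpha\beta}r_\alpha r_\beta$,
and
\[
\int_\R|r_\alpha r_\beta|^2\rd E=\frac{2\pi}{\eta(\Delta_{\alpha\beta}^2+4\eta^2)} .
\]
This gives the first identity. The second follows from
$\eta\partial_\eta\kappa=-2\kappa(1-\kappa)$. Finally,
$\cM(1)\le\frac12\|[H_0,X]\|_F^2\lesssim N$.
\end{proof}

Ballistic motion, $\cM\sim N\eta^{-2}$, thus requires $\cV\ll\cM$. We shall
prove that $\cM\lesssim\cV+N$.

The quantity $\cV$ measures the failure of the past and future displacements to
be opposite. To express it site by site, let
\[
U:=(H-\bar z)(H-z)^{-1}=I+2\ri\eta R,\qquad Z:=U^*XU+UXU^*-2X .
\]
The matrix $U$ is unitary and symmetric. It propagates waves with energy near
$E$ for a time of order $1/\eta$, and $Z$ is the corresponding second
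difference of the position. Define
\[
V_x:=\|Z\overline{\psi_x}\|^2+\frac{|\psi_x^*(X-X_x)\psi_x|^2}{\|\psi_x\|^2}.
\]

\begin{lemma}[Bound on $\sum V_x$]\label{lem:V}
$\displaystyle\frac\eta\pi\int_\R\Ex\sum_xV_x\rd E\lesssim\cV(\eta)$.
\end{lemma}

\begin{proof}
Let
\[
\cD:=\sum_{\alpha,\beta}X_{\alpha\beta}^2\,
\frac{|r_\alpha-r_\beta|^4}{\max\{|r_\alpha|,|r_\beta|\}^2}.
\]
The eigenvalues $1+2\ri\eta r_\alpha$ of $U$ have modulus one, so that
$Z_{\alpha\beta}=-4\eta^2X_{\alpha\beta}|r_\alpha-r_\beta|^2$. Since
$|r_\alpha|\le1/\eta$,
\[
\sum_x\|Z\overline{\psi_x}\|^2=\|ZR^*\|_F^2\le16\,\cD .
\]

Let $\delta^\alpha\in\R$ be the coordinates of $\delta_x$ in the eigenbasis.
Since $X-X_x$ is real and symmetric and annihilates $\delta_x$,
\[
\psi_x^*(X-X_x)\psi_x
=-\tfrac12\sum_{\alpha,\beta}\delta^\alpha\delta^\beta X_{\alpha\beta}
|r_\alpha-r_\beta|^2=-\psi_x^*F\delta_x .
\]
Here $F_{\alpha\beta}:=\tau_{\alpha\beta}X_{\alpha\beta}|r_\alpha-r_\beta|^2/\overline{r_\alpha}$,
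where $\tau_{\alpha\beta}$ is $1$, $\frac12$ or $0$ according as $|r_\alpha|$
is greater than, equal to or less than $|r_\beta|$. The matrix $F$ does not
depend on $x$. Hence the second terms in the $V_x$ sum to at most
$\|F\|_F^2\le\cD$.

It remains to integrate $\cD$. If $|r_\alpha|\ge|r_\beta|$ then
$|E_\beta-E|\ge|\Delta_{\alpha\beta}|/2$, and so
\[
\frac{|r_\alpha-r_\beta|^4}{|r_\alpha|^2}
=\Delta_{\alpha\beta}^4|r_\alpha|^2|r_\beta|^4
\le16\,\kappa_{\alpha\beta}^2|r_\alpha|^2 .
\]
Since $\int|r_\alpha|^2\rd E=\pi/\eta$, we obtain
$\frac\eta\pi\int\Ex\,\cD\rd E\le32\,\cV$.
\end{proof}

It now suffices to bound $\Ex\sum W_x$ by $\Ex\sum(V_x+\|\psi_x\|^2)$ for each
fixed $z$. In \S\ref{sec:site} we do this at the sites where $\nu_x$ is not
small. In \S\ref{sec:box} we show that those sites carry a fixed share of
$\Ex\sum W_x$.

\subsection{The key result about a single site}\label{sec:site}

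Changing $\omega_x$ rotates the phase of the wave leaving $x$ relative to the
wave arriving at $x$, and changes nothing else in $U$. The next lemma shows
that $Z$ cannot be small for all values of this phase unless the outgoing wave
stays close to $x$.

\begin{lemma}[Sites with a large density of states]\label{lem:site}
For each $\tau>0$ there is a constant $C_\tau$ such that
\[
\Ex\big[W_x\one_{\nu_x\ge\tau}\big]\le C_\tau\,\Ex V_x
\qquad\text{for all }x\text{ and }z .
\]
\end{lemma}

\begin{proof}
We fix $\omega_y$ for $y\ne x$ and use Lemma \ref{lem:one}. Adding a constant
to $X$ does not change $Z$, so we may assume that $X_x=0$. The unit vector
$\phi:=\hat\psi/\|\hat\psi\|$ is independent of $\omega=\omega_x$.

\emph{Step 1: the dependence of $Z$ on the phase.}
By \eqref{eq:rankone} and \eqref{eq:phase},
\[
U=U_0+\zeta\,\phi\phi^T,
\]
where $U_0$ is symmetric and independent of $\omega$. From
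$U\overline{\psi_x}=(H-\bar z)RR^*\delta_x=\psi_x$ we get $U\bar\phi=\zeta\phi$.
Hence $U_0\bar\phi=0$, and $UU^*=I$ gives $U_0U_0^*=I-\phi\phi^*$.

Expanding the definition of $Z$ gives
\[
Z\bar\phi=\zeta C_1+C_0+\bar\zeta C_{-1},\qquad
C_1=U_0^*X\phi+\phi\,(\phi^TXU_0^*\bar\phi),
\]
with vectors $C_1$, $C_0$, $C_{-1}$ independent of $\omega$. Since $X$ and
$U_0^*$ are symmetric, the scalar $\phi^TXU_0^*\bar\phi$ equals its transpose
$\phi^*U_0^*X\phi$. Therefore $C_1=(I+\phi\phi^*)U_0^*X\phi$, and
\begin{equation}\label{eq:C1}
\|C_1\|^2\ge\|U_0^*X\phi\|^2=\|X\phi\|^2-|\phi^*X\phi|^2 .
\end{equation}

\emph{Step 2: a lower bound for $V_x$.}
Projecting onto $C_1$ shows that
$\|Z\bar\phi\|\ge\|C_1\|\,|\zeta-\zeta_1|\,|\zeta-\zeta_2|$ for some
$\zeta_1,\zeta_2\in\mathbb C$. On a $\theta$-interval of length $\vartheta$,
the right-hand side is $\gtrsim\vartheta^2\|C_1\|$ on at least half of the
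interval. By \eqref{eq:phase},
\[
\eta V_x\rd\omega=\big(\|Z\bar\phi\|^2+|\phi^*X\phi|^2\big)|\mathrm d\theta|,
\qquad\eta W_x=\nu_x\|X\phi\|^2 .
\]
Let $J\subset[0,1]$ be an interval on which $\theta$ changes by $\vartheta$.
By \eqref{eq:C1},
\begin{equation}\label{eq:lower}
\int_0^1\eta V_x\,q_x\rd\omega\gtrsim\big(\min_Jq_x\big)\,\vartheta^5\,\|X\phi\|^2 .
\end{equation}

\emph{Step 3: comparison.}
In this step the constants depend on $\tau$. We may assume that $\nu_x\ge\tau$
for some $\omega\in[0,1]$. Wherever this holds,
$|\omega-\Sigma|^2\le v/\tau$. In particular $|\Sigma|\lesssim1$.

Put $q_*:=m(u)^a$ if $\Sigma$ is resonant, and $q_*:=0$ otherwise. In both
cases $q_x(\omega)\lesssim q_*+|\omega-\Sigma|^a$ on $[0,1]$. Since
$\int\nu_x\rd\omega\le\pi$ and $a\ge9$,
\[
\int_0^1\one_{\nu_x\ge\tau}\,\nu_xq_x\rd\omega
\lesssim q_*+v\int_{|\omega-\Sigma|^2\le v/\tau}|\omega-\Sigma|^{a-2}\rd\omega
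\lesssim q_*+v^{(a+1)/2}\lesssim q_*+v^5 .
\]
Now apply \eqref{eq:lower} twice. For $J=[\frac14,\frac34]$ we have
$\vartheta\gtrsim v$. If $\Sigma$ is resonant, then for $J=J_\Sigma$ we have
$\vartheta=\pi/2$. Thus
$\int\eta V_xq_x\rd\omega\gtrsim(q_*+v^5)\|X\phi\|^2$, and the lemma follows.
\end{proof}

\subsection{The key results about a box}\label{sec:box}

Lemma \ref{lem:site} says nothing about a wave that passes only through sites
where $\nu_x$ is tiny. To exclude this we shift all the variables in a box
together. A wave that reaches the middle of the box is an approximate
eigenfunction of the box, and so a small shift makes it resonate.

Let $\cB$ be the set of sites in a half-open cube of side $L\ge8$. Let $\cB'$
be the set of sites in the concentric half-open cube of side $L/2$, and let
$X_\cB$ be the relevant coordinate of the centre. Define the matrix $f$, with
rows $f_y$, by
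\[
f_{yx}:=R_{yx}(X_x-X_\cB),\qquad y\in\cB,\ x\notin\cB .
\]
Then
\begin{equation}\label{eq:fW}
\big|\,\|f_y\|-W_y^{1/2}\big|\le L\|\psi_y\| .
\end{equation}

By the Schur complement formula, the $\cB\times\cB$ block of $R$ is
\[
G=(H_\cB-z-\Sigma_\cB)^{-1},\qquad\text{and}\qquad f=Gb .
\]
Here $H_\cB$ is the corresponding block of $H$, and $\Sigma_\cB$ and $b$ do not
depend on $\omega_\cB:=(\omega_y)_{y\in\cB}$. The nonzero rows of $b$, and the
nonzero rows and columns of $\Sigma_\cB$, belong to sites within distance $1$
of the boundary of the cube. Moreover $\Imag\Sigma_\cB\ge0$. With
$D:=(\eta+\Imag\Sigma_\cB)^{1/2}$ we have $\Imag G=G^*D^2G$.

Set
\[
\Theta_y:=\|f_y\|^2\frac{\nu_y}{1+\nu_y},\qquad
\Theta:=\sum_{y\in\cB}\Theta_y,\qquad c_d:=\frac{2^{-d}}{24}.
\]
We call a configuration \emph{central} if
$\sum_{y\in\cB'}\|f_y\|^2\ge c_d\|f\|_F^2$. We shall need the following
elementary fact.

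\begin{lemma}[Rational weights]\label{lem:rational}
Let $w=|P_1/P_2|^2$, where $P_1$ and $P_2$ are polynomials of degree at most
$n$ and $P_2$ has no real zero. Let $\cC\subset\R$ be a bounded union of at
most $n$ intervals, with $\int_\cC w>0$. Then there is an interval
$J\subset\cC$ such that $\int_\cC w\le C_n|J|\inf_Jw$.
\end{lemma}

\begin{proof}
The case of constant $w$ is clear. Otherwise let $\zeta_j$ be the zeros of
$P_1P_2$. Divide $\R$ according to which of the numbers
$\operatorname{Re}\zeta_j$ is nearest, and call the nearest one $s_*$. On such
a piece, $|s-\zeta_j|$ is comparable to $\max\{|s-s_*|,|s_*-\zeta_j|\}$ for
every $j$.

Divide further at $s_*$ and at the points $s_*\pm|s_*-\zeta_j|$. This splits
$\cC$ into a number of intervals bounded in terms of $n$. On each of them $w$
is comparable to a multiple of $|s-s_*|^{2j}$ for some $j\in\mathbb Z$. Choose
the interval with the largest integral, and write it as
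$s_1\le|s-s_*|\le s_2$. Since $2j\ne-1$, a fixed share of its integral lies
where $|s-s_*|\ge s_2/2$ (if $j\ge0$) or where $|s-s_*|\le2s_1$ (if $j<0$).
Take $J$ to be that part.
\end{proof}

\begin{lemma}[Central waves resonate]\label{lem:line}
There is a constant $\Lambda\ge1$, independent of $L$, with the following
property. Let $\epsilon:=\Lambda/L\le1/8$. Let $\mathcal G$ be the event that
the configuration is central and $m(\omega_y)\ge2\epsilon$ for all $y\in\cB$.
Then
\[
\Ex\big[\|f\|_F^2\,\one_{\mathcal G}\big]\le C_L\,\Ex\,\Theta .
\]
\end{lemma}

\begin{proof}
Fix the variables outside $\cB$, and consider a line
$\omega_\cB+s(1,\dots,1)$, $s\in\R$. Along it $G_s=(G^{-1}+s)^{-1}$ and
$f(s)=G_sb$. The spectrum of $G^{-1}$ lies in the open lower half-plane, so
contour integration gives
\begin{equation}\label{eq:isometry}
\int_\R G_s^*D^2G_s\rd s=\int_\R\Imag G_s\rd s=\pi I .
\end{equation}

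\emph{Step 1.} We claim that if $s_0$ is central and $f_0:=f(s_0)$, then
\begin{equation}\label{eq:douglas}
\|f_0\|_F^2\lesssim\int_{|s-s_0|\le\epsilon}
\frac{\|D(f(s)-f_0)\|_F^2}{(s-s_0)^2}\rd s .
\end{equation}
Let $0\le\chi\le1$ be a diagonal cut-off with Lipschitz constant $O(1/L)$. We
take it equal to $1$ on $\cB'$ and to $0$ within distance $1$ of the boundary
of the cube. Then $\chi b=0$ and $\chi\Sigma_\cB=\Sigma_\cB\chi=0$. Hence
\[
r:=G_{s_0}^{-1}\chi f_0=[H_\cB,\chi]f_0,\qquad\|r\|_F\lesssim\|f_0\|_F/L .
\]
It follows that
$\|D\chi f_0\|_F^2=-\Imag\langle r,\chi f_0\rangle\lesssim\|f_0\|_F^2/L$.

Since $(s-s_0)G_s\chi f_0=\chi f_0-G_sr$, the identity \eqref{eq:isometry}
gives
\[
\int_{|s-s_0|>\epsilon}\|DG_s\chi f_0\|_F^2\rd s
\le\frac4\epsilon\|D\chi f_0\|_F^2+\frac{2\pi}{\epsilon^2}\|r\|_F^2
\lesssim\frac{\|f_0\|_F^2}\Lambda .
\]
By centrality, \eqref{eq:isometry} and the Cauchy--Schwarz inequality,
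\begin{align*}
\pi c_d\|f_0\|_F^2&\le\pi\langle f_0,\chi f_0\rangle
=\int_\R\langle DG_sf_0,DG_s\chi f_0\rangle\rd s\\
&\le\pi^{1/2}\|f_0\|_F
\Big(\int_{|s-s_0|\le\epsilon}\|DG_sf_0\|_F^2\rd s\Big)^{1/2}
+C\Lambda^{-1/2}\|f_0\|_F^2 .
\end{align*}
We fix $\Lambda$ so large that the last term can be absorbed. Then
\eqref{eq:douglas} follows from $(s-s_0)G_sf_0=f_0-f(s)$.

\emph{Step 2.} We have $f'=-G_sf$ and $\|DG_s\delta_y\|^2=\nu_y$. With
$\Xi:=\sum_{y\in\cB}(1+\nu_y)$, this gives
\[
\|Df'\|_F\le\sum_{y\in\cB}\nu_y^{1/2}\|f_y\|\le\Xi^{1/2}\Theta^{1/2}.
\]
Therefore
\begin{equation}\label{eq:increment}
\|D(f(s)-f_0)\|_F^2\le\Big|\int_{s_0}^s\Xi\Big|\,\Big|\int_{s_0}^s\Theta\Big| .
\end{equation}

\emph{Step 3.} From now on the constants depend on $L$. Let $I_0$ be the
interval of $s$ on which every $m(\omega_y+s)$ is at least $2\epsilon$. Let
$I_1$ be its $\epsilon$-neighbourhood, and let $\cC\subset I_0$ be the set of
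central points. By \eqref{eq:isometry}, $\int_{I_1}\Xi\lesssim1$.

By Cramer's rule, $\|f(s)\|_F^2$ is a nonnegative polynomial divided by
$|\det(G^{-1}+s)|^2$, and a nonnegative polynomial is the squared modulus of a
polynomial. The set $\cC$ is defined by a polynomial inequality. All the
degrees are at most $2\#\cB$. If $\int_\cC\|f\|_F^2>0$, Lemma
\ref{lem:rational} therefore gives an interval $J\subset\cC$ with
\[
\int_\cC\|f\|_F^2\rd s\lesssim|J|\,\|f(s_0)\|_F^2\qquad\text{for all }s_0\in J .
\]
By the weak-type $(1,1)$ bound for the Hardy--Littlewood maximal function, we
can choose $s_0\in J$ so that, for all $s\in I_1$,
\[
\Big|\int_{s_0}^s\Theta\Big|\lesssim\min\Big\{1,\frac{|s-s_0|}{|J|}\Big\}\int_{I_1}\Theta,
\qquad
\Big|\int_{s_0}^s\Xi\Big|\lesssim\min\Big\{1,\frac{|s-s_0|}{|J|}\Big\}.
\]
Inserting these bounds and \eqref{eq:increment} into \eqref{eq:douglas} gives
$\|f(s_0)\|_F^2\lesssim|J|^{-1}\int_{I_1}\Theta$. Hence
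\[
\int_\cC\|f\|_F^2\rd s\lesssim\int_{I_1}\Theta\rd s .
\]
On $I_1$ every $m(\omega_y+s)$ is at least $\epsilon$. The joint density of
$\omega_\cB$ is therefore bounded above and below there, by constants depending
on $L$. Integrating over all lines completes the proof.
\end{proof}

The shift in Lemma \ref{lem:line} must not leave the support of the disorder.
The next lemma deals with the configurations for which it might.

\begin{lemma}[Values near the ends of the support]\label{lem:ends}
For $x,y\in\cB$ and $0<\epsilon\le1/8$,
\[
\Ex\big[\|f_y\|^2\one_{m(\omega_x)<2\epsilon}\big]
\lesssim\epsilon^{a-1}\,\Ex\|f_y\|^2+\Ex\,(\Theta_x+\Theta_y),
\]
with a constant independent of $L$ and $\epsilon$.
\end{lemma}

\begin{proof}
Fix all the variables except $\omega=\omega_x$. Let $\beta$ be the $y$-th
component of $\hat\psi$. By \eqref{eq:rankone} there are vectors $f^0$ and
$\hat f$, independent of $\omega$, such that
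\[
f_y=f^0+g\beta\hat f,\qquad f_x=g\hat f,\qquad R_{yy}=R^0_{yy}+g\beta^2 .
\]
Thus $f_y=g\,n(\omega)$, where $n$ is affine with slope $f^0$. Let
$n_*:=\max_{[0,1]}\|n\|$. Since $|g|\ge(1+|\Sigma|)^{-1}$,
\begin{equation}\label{eq:total}
\frac{n_*^2}{(1+|\Sigma|)^2}\lesssim\int_0^1\|f_y\|^2q_x\rd\omega .
\end{equation}
We split the set $\{m(\omega)<2\epsilon\}$ into two parts.

Where $|\omega-\Sigma|\ge m(\omega)/4$ we have
$|g|\lesssim m(\omega)^{-1}(1+|\Sigma|)^{-1}$. This part contributes
$O(\epsilon^{a-1})$ times the left-hand side of \eqref{eq:total}.

If the remaining part is not empty, then $\Sigma$ is resonant and
$q_x\sim m(u)^a$ on that part. Since $\|f^0\|\le2n_*$ and
$\int|g|^2\rd\omega\le\pi/v$, its contribution is
\[
\lesssim\epsilon^{a+1}n_*^2+m(u)^a\,|\beta|^2\|\hat f\|^2/v .
\]
The first term is controlled by \eqref{eq:total}, because $|\Sigma|\lesssim1$.
By \eqref{eq:res}, the second is controlled if
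\begin{equation}\label{eq:want}
\Theta_x+\Theta_y\gtrsim|\beta|^2\|\hat f\|^2/v^2
\end{equation}
on a subset of $J_\Sigma$ of measure $\gtrsim v$.

If $|\beta|\le1$, then by \eqref{eq:res} $\Theta_x$ satisfies \eqref{eq:want}
on all of $J_\Sigma$.

Suppose that $|\beta|>1$. By \eqref{eq:phase}, $\nu_y$ is a sinusoid in
$2\theta$ with amplitude $|\beta|^2/(2v)\ge1$. It is nonnegative for all
$\theta\in(0,\pi)$, since $H$ is self-adjoint for every real $\omega$. Hence
$\nu_y\gtrsim1$ outside a set of $\theta$ of measure $\pi/8$. Next, projecting
$f_y$ onto $\hat f$ gives
\[
\|f_y\|\ge|\beta|\,\|\hat f\|\,|\zeta-\zeta_1|/(2v)
\]
for some $\zeta_1\in\mathbb C$. This is $\gtrsim|\beta|\|\hat f\|/v$ outside
another set of measure $\pi/8$. So $\Theta_y$ satisfies \eqref{eq:want} for at
least half of the $\theta\in[\pi/4,3\pi/4]$. Since
$\mathrm d\omega\sim v|\mathrm d\theta|$ there, the proof is complete.
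\end{proof}

\subsection{Bounding the mean-square displacement}

\begin{lemma}[Bound on $\sum W_x$]\label{lem:W}
For all $z$,
$\displaystyle\Ex\sum_xW_x\lesssim\Ex\sum_x\big(V_x+\|\psi_x\|^2\big)$.
\end{lemma}

\begin{proof}
Consider a box $\cB$, and let $\epsilon=\Lambda/L$. In a configuration that is
not central, $\sum_{\cB'}\|f_y\|^2\le c_d\|f\|_F^2$. For central
configurations we use Lemma \ref{lem:line}, together with Lemma \ref{lem:ends}
summed over $x,y\in\cB$. Since $\#\cB\lesssim L^d$, this gives
\[
\Ex\sum_{y\in\cB'}\|f_y\|^2\le\big(c_d+CL^{d+1-a}\big)\Ex\|f\|_F^2+C_L\Ex\,\Theta,
\]
with $C$ independent of $L$. As $a>d+1$, we can fix $L\ge8\Lambda$ with
$CL^{d+1-a}\le c_d$. We then set $\tau:=c_d/C_L$ and use
$\Theta_y\le\|f_y\|^2(\tau+\one_{\nu_y\ge\tau})$ to obtain
\[
\Ex\sum_{y\in\cB'}\|f_y\|^2\le3c_d\,\Ex\sum_{y\in\cB}\|f_y\|^2
+C_L\,\Ex\sum_{y\in\cB}\|f_y\|^2\one_{\nu_y\ge\tau}.
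\]
By \eqref{eq:fW},
\[
\Ex\sum_{y\in\cB'}W_y\le12c_d\,\Ex\sum_{y\in\cB}W_y
+C\,\Ex\sum_{y\in\cB}\big(W_y\one_{\nu_y\ge\tau}+\|\psi_y\|^2\big).
\]
Now sum over a family of boxes whose inner cubes tile $\R^d$. Each site lies in
one $\cB'$ and in $2^d$ of the $\cB$. Since $12c_d2^d=\frac12$, the first term
on the right can be absorbed. The result then follows from Lemma
\ref{lem:site}.
\end{proof}

\begin{theorem}[Sub-ballistic transport]\label{thm:transport}
Let $H$ be given by \eqref{eq:H}, and let Assumption \ref{ass:disorder} hold.
There are $\gamma\in(0,1]$ and $C>0$, depending only on $d$, $n_0$ and $a$,
such that
\[
\frac\eta\pi\int_\R\Ex\big\|[X,(H-E-\ri\eta)^{-1}]\big\|_F^2\rd E
\le CN\eta^{-2+\gamma}\qquad\text{for all }0<\eta\le1 .
\]
\end{theorem}

\begin{proof}
We integrate the bound of Lemma \ref{lem:W} in $E$. By Lemma \ref{lem:V} and
the identity $\frac\eta\pi\int\|\psi_x\|^2\rd E=1$, there is a constant
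$C'\ge4$ with $\cM\le C'(\cV+N)$. Set $\gamma:=4/C'$. Then \eqref{eq:ode}
gives
\[
-\eta\cM'\le(2-\gamma)\cM+4N .
\]
Hence $\eta^{2-\gamma}\big(\cM+4N/(2-\gamma)\big)$ is nondecreasing in $\eta$.
Its value at $\eta=1$ is $O(N)$.
\end{proof}

\begin{corollary}[The Anderson model]\label{cor:anderson}
Let $H=-\Delta+\lambda\diag(\omega_x)$ on $\ell^2(\mathbb Z^d)$, where $d\ge1$
and $\lambda>0$. Let the $\omega_x$ be identically distributed and satisfy
Assumption \ref{ass:disorder}. Then there are $\gamma>0$ and $C>0$ such that
\[
\Ex\sum_{x\in\mathbb Z^d}|x|^2\,\big|\re^{-\ri tH}(x,0)\big|^2\le Ct^{2-\gamma}
\qquad\text{for all }t\ge1 .
\]
\end{corollary}

\begin{proof}
The left-hand side is $O(t^2)$. After rescaling time, we may therefore replace
$H$ by $H/\lambda$. Let $H_n$ be its restriction to a cube of side $n$.

For $\eta=1/t$ we have
$|\re^{-\ri tE_\alpha}-\re^{-\ri tE_\beta}|^2\le8\kappa_{\alpha\beta}$. By
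\eqref{eq:ode} and Theorem \ref{thm:transport},
\[
\frac1N\,\Ex\sum_{x,y}(X_x-X_y)^2\big|\re^{-\ri tH_n}(x,y)\big|^2
\le\frac{4\cM(1/t)}N\lesssim t^{2-\gamma}.
\]
Restrict the sum to $|x-y|\le K$, and to those $y$ at distance at least
$\sqrt n$ from the boundary. By the exponential series, these entries converge
uniformly to those of $\re^{-\ri tH}$ as $n\to\infty$. Now use translation
invariance, let $K\to\infty$, and sum over the $d$ coordinates.
\end{proof}

\section{Matrices and convergence of the iterative method}

We return to the setting of \S\ref{sec:dd}. Probabilities are taken over $t$,
the $\omega_x$, and the radii $r_Q$. We count exact arithmetic operations. As
usual, a singular value decomposition of order $n$ is counted as $\tO(n^3)$
operations.

\subsection{From transport to the size of the coarse correction}

Let $\gamma$ be given by Theorem \ref{thm:transport}, and choose
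\[
\ell:=\eta^{-1+\gamma/12}.
\]

\begin{lemma}[Cost of the preconditioner]\label{lem:cost}
The preconditioner $B_\eta^{-1}$ can be constructed in $\tO(k^3\eta^{-6})$
operations. With probability $1-O(\eta^{\gamma/2})$, both it and its adjoint
can be applied in $\tO(k^3\ell)$ operations.
\end{lemma}

\begin{proof}
We factorise the $O((k/\ell)^3)$ subdomain matrices in $Y_1$ by nested
dissection \cite{Ge73,LRT79}. For a local matrix on a cube of side $l$ this
takes $O(l^6)$ operations, and the factors have $O(l^4)$ entries. No pivoting
is needed, since all principal submatrices are invertible. Thus $Y_1$ costs
$\tO(k^3\ell^3)$ to set up and $\tO(k^3\ell)$ to apply.

Computing $\widehat R$ and the singular value decompositions by dense linear
algebra costs $\tO((k/\ell')^3\ell'^{\,9})=\tO(k^3\eta^{-6})$. By (W1),
$T_{\rm near}$ has $O(k^3\ell)$ entries, and each retained singular vector has
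$O(\ell'^{\,3}/\ell)$ entries. It remains to bound $n_{\rm cs}$.

We have $A_\eta^{-1}-R=\ri RSA_\eta^{-1}$. By \eqref{eq:A} and Lemma
\ref{lem:local},
\[
\|\widehat R-R\|_F^2\lesssim k^2\eta^{-4}\le k^3 .
\]
Since $E$ is uniform on $[1,2]$, Theorem \ref{thm:transport}, applied to each
of the three coordinates, gives
\[
\Ex\sum_{|\bp_x-\bp_y|>6\ell}|R_{xy}|^2\lesssim k^3\eta^{-3+\gamma}\ell^{-2}.
\]
The right-hand side is at least $k^3$, so the same bound holds for
$\widehat R$. The walls are independent of $\widehat R$. Hence, by (W2),
\[
\Ex\|T_{\rm far}\|_F^2\lesssim k^3\eta^{-3+\gamma}\ell^{-4}.
\]
By \eqref{eq:ncs} and Markov's inequality,
$n_{\rm cs}\le k^3\eta^{-3+\gamma/2}\ell^{-4}$ with probability
$1-O(\eta^{\gamma/2})$. On this event the cost of applying $T_{\rm coarse}$ is
\[
O\big(n_{\rm cs}\,\ell'^{\,3}/\ell\big)
=\tO\big(k^3\eta^{-6+\gamma/2}\ell^{-5}\big)=\tO(k^3\ell). \qedhere
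\]
\end{proof}

\subsection{The main results}

The first result is requirement (ii) of \S\ref{sec:cost}. It holds in the
weighted norm
\[
\|w\|_*^2:=\|Pw\|^2+\eta^{-1}\|(I-P)w\|^2 .
\]

\begin{theorem}[Convergence for the problem with absorption]\label{thm:ii}
There is a $k_0$ such that, for $k\ge k_0$ and for every realisation of the
medium and of the walls,
\[
\|I-A_\eta B_\eta^{-1}\|_*\le\tfrac12 .
\]
Consequently, right-preconditioned GMRES in the corresponding inner product
reduces the residual by a factor $2^{-j}$ in $j$ iterations.
\end{theorem}

\begin{proof}
The imaginary part of $A_\Gamma$ is at most $-P-\eta(I-P)$. For $w'=Yw$ this
gives
\[
\|Pw'\|^2+\eta\|(I-P)w'\|^2\le|\langle w,w'\rangle|
\le\|w\|_*\big(\|Pw'\|^2+\eta\|(I-P)w'\|^2\big)^{1/2}.
\]
Hence $\|PYw\|\le\|w\|_*$, and in particular $\|PYP\|\le1$.

Let $B_0^{-1}$ be given by \eqref{eq:B} with $Y_1$ replaced by $Y$. By
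\eqref{eq:woodbury} and the identity $A_\eta Y=I+\ri PY$,
\[
I-A_\eta B_0^{-1}=-(P+\ri PYP)(T-\widetilde T)PY .
\]
The range of this operator is supported on $\Gamma$, where $\|\cdot\|_*$ and
$\|\cdot\|$ agree. By \eqref{eq:Tapprox}, its norm is at most $2/7$. Finally,
Lemma \ref{lem:local} gives $\|B_\eta^{-1}-B_0^{-1}\|\lesssim k^{-5}\eta^{-2}$,
and $\|w\|\le\|w\|_*\le\eta^{-1/2}\|w\|$. So the bound $\frac12$ holds for
large $k$.
\end{proof}

\begin{theorem}[Cost of solving the Maxwell system]\label{thm:main}
Let $\varepsilon$, $\mu$ and $\sigma$ be arbitrary coefficients as in
\eqref{eq:pde}, and let $\lambda>0$. Let $A$ be the perturbed matrix of
\S\ref{sec:random}, and let $\rho=\|A^{-1}\|$. There are constants
$c,C,k_0>0$, which depend on the coefficients only through their bounds, such
that the following holds for $k\ge k_0$ with probability at least $1-Ck^{-c}$.

If $\rho<\infty$, then for every right-hand side $\mathbf b$ and every
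$\tol\in(0,1)$, a vector $\mathbf x$ with
$\|A\mathbf x-\mathbf b\|\le\tol\,\|\mathbf b\|$ is computed in at most
\[
C\,k^{3-c}(k+\rho)\log(2/\tol)
\]
operations, including the set-up. If $\sigma\ge\sigma_0>0$, the number of
operations is $O\big(k^{4-c}\log(2/\tol)\big)$.
\end{theorem}

\begin{proof}
Let
\[
B^{-1}:=B_\eta^{-1}\sum_{0\le i<j}(I-A_\eta B_\eta^{-1})^i .
\]
By Theorem \ref{thm:ii}, $\|I-A_\eta B^{-1}\|\le\eta^{-1/2}2^{-j}$, which is at
most $\frac12$ for some $j=O(\log k)$. Moreover
\[
\|AA_\eta^{-1}\|=\|I+\ri\eta A_\eta^{-1}\|\le2,\qquad
\|A_\eta A^{-1}\|=\|I-\ri\eta A^{-1}\|\le1+\eta\rho .
\]
Thus $AB^{-1}$ has condition number at most $6(1+\eta\rho)$. Conjugate
gradients on the normal equations for $AB^{-1}$ reaches the tolerance in
$O\big((1+\eta\rho)\log(2/\tol)\big)$ iterations.

By Lemma \ref{lem:cost}, with probability $1-O(k^{-\gamma/14})$ the total cost
is
\[
\tO\big(k^3\eta^{-6}+k^3\ell(1+\eta\rho)\log(2/\tol)\big).
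\]
Here $\eta^{-6}=k^{6/7}$, $\ell\le k^{1/7}$ and $\ell\eta=k^{-\gamma/84}$. The
theorem follows with $c=\gamma/100$.
\end{proof}

\begin{remark}[Scope of the result]
The proof uses only the structure \eqref{eq:A}. It therefore applies equally to
the Helmholtz equation and to time-harmonic elasticity. The method does not use
fast matrix multiplication, and every subdomain matrix has an inverse of norm
at most $k^{1/7}$. We have not carried out a rounding error analysis.
\end{remark}

\begin{remark}[Where the disorder is used]
The disorder enters only through the bound on $n_{\rm cs}$. For an arbitrary
medium, taking $\ell=1/\eta$ recovers the cost $k^3\rho$ of \S\ref{sec:cost}.
Any improvement of the exponent $\gamma$ in Theorem \ref{thm:transport}
improves $c$ without a change to the method.
\end{remark}

\begin{thebibliography}{99}
\footnotesize

\bibitem{AM93} M.~Aizenman and S.~Molchanov, \emph{Localization at large
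disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys.
157 (1993), 245--278.

\bibitem{Am15} P.~Amestoy, C.~Ashcraft, O.~Boiteau, A.~Buttari,
J.-Y.~L'Excellent and C.~Weisbecker, \emph{Improving multifrontal methods by
means of block low-rank representations}, SIAM J. Sci. Comput. 37 (2015),
A1451--A1474.

\bibitem{Au26} Y.~Augenstein, \emph{Maxwell's equations are universal for
sparse linear algebra}, arXiv:2610.38913.

\bibitem{BDH25} A.~Black, R.~Drogin and F.~Hern\'andez, \emph{Self-consistent
equations and quantum diffusion for the Anderson model}, preprint, 2025.

\bibitem{BDGST} M.~Bonazzoli, V.~Dolean, I.~G.~Graham, E.~A.~Spence and
P.-H.~Tournier, \emph{Domain decomposition preconditioning for the
high-frequency time-harmonic Maxwell equations with absorption}, Math. Comp. 88
(2019), 2559--2604.

\bibitem{CGSY26} L.~Cen, S.~Gong, E.~A.~Spence and Y.~Yu, \emph{Convergence of
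parallel overlapping domain decomposition methods with impedance boundary
conditions for time-harmonic Maxwell equations in heterogeneous media},
arXiv:2606.04982.

\bibitem{CT73} J.-M.~Combes and L.~Thomas, \emph{Asymptotic behaviour of
eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. 34
(1973), 251--270.

\bibitem{De91} B.~Despr\'es, \emph{M\'ethodes de d\'ecomposition de domaine pour
les probl\`emes de propagation d'ondes en r\'egime harmonique}, thesis,
Universit\'e Paris IX, 1991.

\bibitem{EY11} B.~Engquist and L.~Ying, \emph{Sweeping preconditioner for the
Helmholtz equation: moving perfectly matched layers}, Multiscale Model. Simul.
9 (2011), 686--710.

\bibitem{EZ18} B.~Engquist and H.~Zhao, \emph{Approximate separability of the
Green's function of the Helmholtz equation in the high frequency limit}, Comm.
Pure Appl. Math. 71 (2018), 2220--2274.

\bibitem{ESY08} L.~Erd\H os, M.~Salmhofer and H.-T.~Yau, \emph{Quantum diffusion
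of the random Schr\"odinger evolution in the scaling limit}, Acta Math. 200
(2008), 211--277.

\bibitem{FK97} A.~Figotin and A.~Klein, \emph{Localization of classical waves
II: electromagnetic waves}, Comm. Math. Phys. 184 (1997), 411--441.

\bibitem{FS83} J.~Fr\"ohlich and T.~Spencer, \emph{Absence of diffusion in the
Anderson tight binding model for large disorder or low energy}, Comm. Math.
Phys. 88 (1983), 151--184.

\bibitem{GS25} J.~Galkowski and E.~A.~Spence, \emph{Convergence theory for
two-level hybrid Schwarz preconditioners for high-frequency Helmholtz
problems}, arXiv:2501.11060.

\bibitem{GST26} J.~Galkowski, E.~A.~Spence and P.-H.~Tournier, \emph{Two-level
hybrid Schwarz preconditioners with preasymptotic piecewise-polynomial coarse
spaces for the high-frequency Helmholtz equation}, arXiv:2610.11774.

\bibitem{GGS15} M.~J.~Gander, I.~G.~Graham and E.~A.~Spence, \emph{Applying
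GMRES to the Helmholtz equation with shifted Laplacian preconditioning: what is
the largest shift for which wavenumber-independent convergence is guaranteed?},
Numer. Math. 131 (2015), 567--614.

\bibitem{Ge73} A.~George, \emph{Nested dissection of a regular finite element
mesh}, SIAM J. Numer. Anal. 10 (1973), 345--363.

\bibitem{GSV17} I.~G.~Graham, E.~A.~Spence and E.~Vainikko, \emph{Domain
decomposition preconditioning for high-frequency Helmholtz problems with
absorption}, Math. Comp. 86 (2017), 2089--2127.

\bibitem{GSZ20} I.~G.~Graham, E.~A.~Spence and J.~Zou, \emph{Domain
decomposition with local impedance conditions for the Helmholtz equation with
absorption}, SIAM J. Numer. Anal. 58 (2020), 2515--2543.

\bibitem{HM08} P.~D.~Hislop and P.~M\"uller, \emph{A lower bound for the density
of states of the lattice Anderson model}, Proc. Amer. Math. Soc. 136 (2008),
2887--2893.

\bibitem{Ke26} J.~A.~Kelner, \emph{Solving linear systems in
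$\widetilde O(mn\log\frac\kappa\epsilon)$ bit operations}, arXiv:2609.38101.

\bibitem{KLM07} A.~Klein, O.~Lenoble and P.~M\"uller, \emph{On Mott's formula
for the ac-conductivity in the Anderson model}, Ann. of Math. 166 (2007),
549--577.

\bibitem{LRT79} R.~J.~Lipton, D.~J.~Rose and R.~E.~Tarjan, \emph{Generalized
nested dissection}, SIAM J. Numer. Anal. 16 (1979), 346--358.

\bibitem{Si90} B.~Simon, \emph{Absence of ballistic motion}, Comm. Math. Phys.
134 (1990), 209--212.

\bibitem{Si00} B.~Simon, \emph{Schr\"odinger operators in the twenty-first
century}, in Mathematical Physics 2000, Imperial College Press, 2000, 283--288.

\bibitem{SW86} B.~Simon and T.~Wolff, \emph{Singular continuous spectrum under
rank one perturbations and localization for random Hamiltonians}, Comm. Pure
Appl. Math. 39 (1986), 75--90.

\bibitem{Sp24} E.~A.~Spence, \emph{Preconditioning FEM discretisations of the
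high-frequency Helmholtz and Maxwell equations by either perturbing the
coefficients or adding absorption}, preprint, 2024.

\bibitem{ST04} D.~A.~Spielman and S.-H.~Teng, \emph{Smoothed analysis of
algorithms: why the simplex algorithm usually takes polynomial time}, J. ACM 51
(2004), 385--463.

\bibitem{We81} F.~Wegner, \emph{Bounds on the density of states in disordered
systems}, Z. Phys. B 44 (1981), 9--15.

\end{thebibliography}

\end{document}
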